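\documentclass[12pt]{article}
\usepackage{fullpage, amsmath, amssymb, amsthm, hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{lemmaA}{Lemma A}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\def\ZZ{\mathbb{Z}}
\def\QQ{\mathbb{Q}}
\def\Zp{\mathbb{Z}_p}
\def\Cp{\mathbb{C}_p}
\def\CC{\mathcal{C}}
\def\WW{\mathcal{W}}
\def\FF{\mathcal{F}}
\def\OO{\mathcal{O}}
\def\tr{\operatorname{tr}}
\def\cl{\mathrm{cl}}
\def\eps{\varepsilon}

\title{On Irreducibility of the Eigencurve over $\mathbb{Q}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an analogue of Maeda's conjecture for $p$-adic families, for every odd prime $p$ and every tame level. Two irreducible components of the eigencurve with the same local type are always joined by a chain of Galois conjugations of classical points.
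\end{abstract}

\section{Introduction}

The cuspidal eigencurve $\CC$ of tame level $N$, due to Coleman--Mazur \cite{CM98} and Buzzard \cite{Buz07}, interpolates the classical eigenforms of finite slope. Several of the original questions about its global geometry now have answers. It is proper over the weight space (\cite{DL16}, after \cite{BC06}, \cite{Cal08} and \cite{DL13}). Its shape near the boundary is known (\cite{BK05}, \cite{LWX17}, \cite{DY23}). For many residual representations it has finitely many irreducible components (\cite{LTXZ}). One reason to study these components is that properties of eigenforms propagate along them. In this way Newton and Thorne \cite{NT21} carry symmetric power functoriality from one form of level one to all the others, using the explicit description of $\CC$ for $p=2$, $N=1$.

Analytic continuation alone never changes the residual representation. But a classical point $f$ has algebraic Hecke eigenvalues, and its Galois conjugates $f^\sigma$ are again points of $\CC$. The map $f\mapsto f^\sigma$ is not $p$-adically continuous, and it preserves neither slopes nor residual representations. Maeda's conjecture \cite{HM97} predicts that all eigenforms of level one and given weight are conjugate. In higher level the local components give further invariants, and Dieulefait, Pacetti and Tsaknias \cite{DPT} ask whether there are others. These questions are open.

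In this paper, we answer the corresponding question for $p$-adic families.

We need two definitions. Two irreducible components of $\CC$ are \emph{adjacent} if one contains a classical point $f$ and the other contains $f^\sigma$ for some $\sigma\in\mathrm{Gal}(\overline{\QQ}/\QQ)$. They are \emph{linked} if they are joined by a finite chain of adjacent components. Next, let $\pi_f$ be the unitary automorphic representation attached to $f$. Classical points $f$ and $g$ have \emph{the same type} if they have the same nebentypus and, for each prime $\ell\mid N$, one of the following holds:
\begin{enumerate}
\item[(1)] $\pi_{f,\ell}$ and $\pi_{g,\ell}$ are square-integrable and isomorphic;
\item[(2)] $\pi_{f,\ell}$ and $\pi_{g,\ell}$ are principal series whose parameters agree on inertia.
\end{enumerate}

Our main result is the following.

\begin{theorem}\label{main}
Let $p$ be an odd prime and let $N$ be prime to $p$. If two classical points of $\CC$ have the same weight and the same type, then the irreducible components through them are linked.
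\end{theorem}

\begin{cor}\label{squarefree}
If $N=1$, all irreducible components of $\CC$ are linked. More generally, if $N$ is odd and squarefree, all $N$-new components with trivial tame character are linked.
\end{cor}

There is no hypothesis on residual representations, ordinary and CM components are included, and no twisting is needed along the chain. A local hypothesis is necessary, since the inertial types at the primes dividing $N$ are preserved up to conjugation. The theorem does not bound the length of the chain, and it does not imply Maeda's conjecture itself.

The closest earlier results are of two kinds. Dieulefait and Pacetti \cite{DP}, following Mazur, connect newforms by chains of congruences modulo varying primes. Here the prime is fixed, and lying on one component is a much finer relation than being congruent. Hida \cite{Hid11} studies the Hecke fields along a single ordinary family. The idea of opposing the $p$-adic analyticity of Hecke eigenvalues to their archimedean size is already present in his work.

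Our approach goes through a trace formula. Let $X$ be the union of the components linked to a given one. We show that the classical points of $X$ satisfy a formula of Eichler--Selberg shape on their own. Let $E_n$ consist of the nonzero integers of absolute value at most $\sqrt n$, together with the roots of $x^2-ax+n$ for $a\in\ZZ$ with $a^2<4n$. The key statement, in a simplified form, is as follows.

\begin{prop}
There is a $k_0$ with the following property. Let $n$ be divisible by $p$ and prime to $N$, and let $\chi$ be a character of $p$-power conductor. Then there are constants $c_\gamma$ such that, for all $k\geq k_0$, the trace of $T_n$ on the classical points of $X$ of weight $k$ and character $\chi$ at $p$ equals
\[
\sum_{\gamma\in E_n}c_\gamma\gamma^{k-1}.
\]
\end{prop}

The trace on \emph{all} points of $X$ is given by a $p$-adic measure. By varying $\chi$ we restrict this measure to a small ball, and the P\'olya--Bertrandias criterion then shows that it has finite support. At first this works only when $n$ is very divisible by $p$, so that the non-classical points contribute little. We use that case to prove that the non-classical points of $X$, after a twist, move in an analytic family as well. The general case follows.

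The rest of the proof is archimedean. Since $E_n$ has only $O(\sqrt n)$ elements, the mean square of the trace in weights near $K$ is controlled by its mean square in weights near $\sqrt n$, where the large sieve gives a better bound. We insert this into the functional equation of $L(s,\pi_f\times\widetilde\pi_g)$ for $f\notin X$ and $g\in X$. The outcome is a short polynomial in the Satake parameters which nearly vanishes off $X$, and another which nearly vanishes on $X$. The space of Satake parameters of a given type is connected, and the Poincar\'e inequality on it shows that one of the two polynomials is small almost everywhere. So $X$ and its complement cannot both have positive density. The halo theorem shows that both do, unless one of them misses the type altogether.

\subsection*{Plan of the paper}
Section 2 recalls what we need about the eigencurve and proves the density statement. Section 3 proves the trace formula. Section 4 contains the archimedean argument and the proofs of Theorem \ref{main} and Corollary \ref{squarefree}. The rationality criterion is proved in the appendix.

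\subsection*{Notations}
The prime $p$ is odd. Fix $\overline{\QQ}\subset\mathbb{C}$ and an embedding $\overline{\QQ}\to\Cp$. We write $|\cdot|$ and $|\cdot|_p$ for the two absolute values, and $v_p$ for the valuation with $v_p(p)=1$. Rigid spaces are over $\Cp$. The weight space $\WW$ parameterizes characters $\kappa$ of $\Zp^\times$. The letter $\chi$ denotes such a character of finite order. A form of weight $k$ whose nebentypus has $p$-part $\chi$ lies over $\chi z^{j}\in\WW$, where $j=k-1$. A \emph{classical point} is one given by a cusp form of weight $k\geq2$ and level $\Gamma_1(Np^m)$ for some $m$. Implied constants may depend on $p$, $N$ and $\eps$, and in Section 4 also on a fixed type.

\section{Families of eigenforms}

\subsection{Cycles and traces}
Let $\CC^+$ be the reduced eigencurve of tame level $\Gamma_1(N)$, formed with $U_p$, the $T_\ell$ for $\ell\nmid Np$, and the diamond operators. Let $\CC\subset\CC^+$ be its cuspidal part, and let $a_p$ be the $U_p$-eigenvalue. Each point $x$ carries a semisimple Galois representation $\rho_x$, whose trace is analytic in $x$. Let $F(\kappa,T)$ be the Fredholm series of $U_p$ on overconvergent modular forms. The curve $\CC^+$ is finite over the spectral curve $F=0$. The image in $\WW$ of an irreducible component of either curve is cofinite in a weight disk, and classical points are Zariski dense in $\CC$ (\cite{CM98}, \cite{Buz07}).

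A \emph{cycle} is a formal sum $\mathcal Z=\sum m_ZZ$ of irreducible components, with integers $m_Z\geq0$. Its fibre $\mathcal Z_\kappa$ is a formal sum of points. For a formal sum of points $Y$ and a function $h$, we put $\tr(h\,|\,Y)=\sum_yY(y)h(y)$. Let $d_Z$ be the generic rank along $Z$ of the sheaf of overconvergent forms. For a union $X$ of components, put $[X]=\sum_{Z\subset X}d_ZZ$. Thus $[\CC]_\kappa$ (resp.\ $[\CC^+]_\kappa$) is the finite slope spectrum, with multiplicities, of the overconvergent cusp forms (resp.\ modular forms) of weight $\kappa$.

Let $[S_k(\chi)]$ be the spectrum of $S_k(\Gamma_1(N)\cap\Gamma_0(p^m),\chi)$, where $p^m$ is the larger of $p$ and the conductor of $\chi$. Let $\theta=q\,d/dq$. We use Coleman's description of the cokernel of $\theta^{k-1}$ in the following form.

\begin{theorem}[\cite{Col96}, \cite{Col97}]\label{coleman}
For $j\geq2$ we have
\[
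[\CC]_{\chi z^j}=[S_{j+1}(\chi)]+\theta^j[\CC^+]_{\chi z^{-j}}.
\]
In particular, the points of $\CC$ over $\chi z^j$ of slope less than $j$ are classical.
\end{theorem}

\begin{defn}
A union $X$ of components of $\CC$ is \emph{stable} if it contains every component linked to one of its components.
\end{defn}

If $X$ is stable, so is the union of the other components, and the two have no classical point in common. Theorem \ref{coleman} therefore gives, for $j\geq 2$,
\begin{equation}\label{split}
[X]_{\chi z^j}=X^{\cl}_{j,\chi}+\theta^jY_{j,\chi},\qquad 0\leq Y_{j,\chi}\leq[\CC^+]_{\chi z^{-j}},
\end{equation}
where $X^{\cl}_{j,\chi}$ is the part of $[S_{j+1}(\chi)]$ supported on $X$. An automorphism $\sigma$ of $\overline{\QQ}$ carries $X^{\cl}_{j,\chi}$ to $X^{\cl}_{j,\chi^\sigma}$.

We will take traces of the following functions. For $n$ prime to $Np$, give $T_n$ the degree $n$. If $\ell\mid N$ and $w$ is an element of the Weil group at $\ell$ inducing the $i$-th power of arithmetic Frobenius, with $i\geq0$, give $t_w=\tr\rho(w)$ the degree $\ell^i$. A \emph{tame monomial} $h_0$ is a formal product of such functions, say with $t$ factors. A \emph{monomial} is a product $h=a_p^rh_0$. Its degree is $n=p^r\deg h_0$, and we put $\|h\|=2^t\deg h_0$.

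We have $|h|_p\leq1$ on $\CC^+$, and $h(\theta^jy)=n^jh(y)$. If $f$ is classical of weight $j+1$, then Deligne's bound and local-global compatibility \cite{Car86} show that $h(f)$ is an algebraic integer, with
\begin{equation}\label{deligne}
h(f^\sigma)=\sigma(h(f)),\qquad |h(f)|\leq\|h\|\,n^{j/2}.
\end{equation}

\begin{lemma}\label{measure}
Let $\mathcal Z$ be a cycle and $h$ a monomial of degree divisible by $p$. There is an $\OO_{\Cp}$-valued measure $\mu$ on $\Zp^\times$ such that $\tr(h\,|\,\mathcal Z_\kappa)=\int\kappa\,d\mu$ for all $\kappa$.
\end{lemma}

\begin{proof}
Let $u$ be $a_p$ or $a_p+ph$. Since $u/a_p\equiv1\bmod p$, the map $(\kappa,u^{-1}):\CC^+\to\WW\times\mathbb A^1$ is finite. The pushforward of $\mathcal Z$ is an effective divisor missing $T=0$. It is therefore the divisor of a unique entire series in $T$ with constant term $1$ (cf.\ \cite[\S1.3]{CM98}). The coefficient of $T$ is $-\tr(u\,|\,\mathcal Z_\kappa)$. Subtracting the two cases, we see that $\tr(h\,|\,\mathcal Z_\kappa)$ is analytic on $\WW$. It is bounded by $1$, so it comes from a measure.
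\end{proof}

\subsection{Types and the boundary of weight space}
For $\ell\mid N$, the restriction to inertia of the Weil--Deligne representation, including its monodromy operator, is the same at all classical points of an irreducible component (\cite{Pau11}; see also \cite{Sah}).

\begin{lemma}\label{types}
Let $Z$ and $Z'$ be irreducible components of $\CC$.
\begin{enumerate}
\item[(i)] If one pair of classical points $f\in Z$, $g\in Z'$ over the same point of $\WW$ has the same type, then every such pair does.
\item[(ii)] Two classical points of $Z$ with the same $\chi$, whose weights are congruent modulo $2(p-1)$, have the same type.
\end{enumerate}
\end{lemma}

\begin{proof}
Only the square-integrable primes $\ell$ need an argument. Let $f\in Z$ be classical, over $\kappa_1$. Since $p$ is odd, the character $\kappa/\kappa_1$ has an analytic square root on the weight disk, trivial at $\kappa_1$. At a classical point of $Z$, the Weil--Deligne representation is an unramified twist of that at $f$. Comparing determinants gives
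\[
t_w=\pm(\kappa/\kappa_1)^{1/2}(\deg t_w)\,t_w(f)
\]
at that point. By Zariski density and irreducibility, the identity holds on all of $Z$ with the sign $+$. This gives (i). In the situation of (ii) the square root is $z^{(k-k_1)/2}$, which disappears in the unitary normalization.
\end{proof}

Put $\varpi=\kappa(1+p)-1$. The following is part of the halo theorem of Diao and Yao. It was first proved for definite quaternion algebras by Liu, Wan and Xiao \cite{LWX17}.

\begin{theorem}[\cite{DY23}, Theorem 1.2]\label{halo}
For some $c>0$, the part of $\CC$ over $0<v_p(\varpi)<c$ is a disjoint union of pieces, each finite and flat over one of these annuli. On each piece $v_p(a_p)/v_p(\varpi)$ is constant.
\end{theorem}

Call $\chi$ \emph{deep} if $v_p(\chi(1+p)-1)<\min(c,1)$. For deep $\chi$, the valuation of $\varpi$ is constant on the closed disk $B$ of radius $p^{-1}$ around $\chi z^{j_1}$. This disk contains $\chi z^j$ for all $j\equiv j_1\bmod p-1$. By the theorem, each irreducible component of $\CC|_B$ maps onto $B$ and has constant slope. Also, an irreducible component of $\CC$ maps onto the boundary annulus of its weight disk. Hence it has a classical point over $\chi z^j$ whenever $\chi$ is deep, $\chi z^j$ lies in its weight disk, and $j$ is large.

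The next proof uses the Atkin--Lehner symmetry of slopes, as in \cite{BP16} and \cite{LWX17}.

\begin{prop}\label{density}
Let $X$ be stable, and let $f\in X$ be classical of weight $k_1$, with deep character $\chi$. For $k\equiv k_1\bmod 2(p-1)$, there are at least $k/(2p-2)-O_f(1)$ classical points of $X$ of weight $k$ with the same type as $f$.
\end{prop}

\begin{proof}
All weights below are congruent to $k_1$ modulo $2(p-1)$. The complex conjugate $\bar f$ lies on $X$; let $s$ be its slope. For each $k'>s+2$, moving along a component through $\bar f$ gives a classical point of weight $k'$ and slope $s$. By Lemma \ref{types} it has the type of $\bar f$. Its complex conjugate has the type of $f$, and has slope $k'-1-s$, because $a_p\bar a_p=p^{k'-1}$. For $k>k'$ we move again, and obtain a classical point of $X$ of weight $k$ with this type and this slope. Different $k'$ give different points.
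\end{proof}

\section{A trace formula for stable unions}

Throughout this section $X$ is stable. We prove the following.

\begin{prop}\label{trace}
There are constants $j_0$ and $A$, depending only on $p$ and $N$, with the following property. For every monomial $h$ of degree $n$ divisible by $p$, and every $\chi$, there are $c_\gamma\in\overline{\QQ}$ with $|c_\gamma|\ll\|h\|n^A$ such that
\[
\tr(h\,|\,X^{\cl}_{j,\chi})=\sum_{\gamma\in E_n}c_\gamma\gamma^j\qquad\text{for all }j\geq j_0.
\]
\end{prop}

For $X=\CC$ and $h=a_p^r$ this is the Eichler--Selberg formula, and the finiteness of the measures below is Koike's formula \cite{Koi75}.

Let $\mu_h$ be the measure attached to $[X]$ by Lemma \ref{measure}. For $m\geq1$ and $a\in\Zp^\times$, put
\[
b_j=\sum_{\chi\bmod p^m}\chi(a)^{-1}\tr(h\,|\,X^{\cl}_{j,\chi}).
\]
By stability and (\ref{deligne}),
\begin{equation}\label{bint}
b_j\in\ZZ,\qquad |b_j|\ll j\,p^{2m}\|h\|\,n^{j/2}.
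\end{equation}
By (\ref{split}), with $\varphi$ denoting Euler's function,
\begin{equation}\label{bpadic}
b_j=\varphi(p^m)\int_{a+p^m\Zp}z^j\,d\mu_h-n^j\sum_{\chi\bmod p^m}\chi(a)^{-1}\tr(h\,|\,Y_{j,\chi}).
\end{equation}

\subsection{Monomials with a high power of $U_p$}
We write $*$ for the conjugation of a quadratic field.

\begin{lemma}\label{steep}
There are constants $j_0$ and $C$, depending only on $p$ and $N$, such that the following holds for $h=a_p^rh_0$ with $r\geq1$ and $\|h\|^4\leq p^r$.
\begin{enumerate}
\item[(i)] The measure $\mu_h$ is a finite sum $\sum c_\alpha\delta_\alpha$. Each $\alpha$ is an algebraic integer of degree at most $2$ whose conjugates have absolute value at most $\sqrt n$, and $c_\alpha\in\QQ(\alpha)$.
\item[(ii)] If $\alpha\notin\QQ$, then $\alpha^*\in p^r\Zp$ and $|c_\alpha^*|_p\leq C^r$.
\item[(iii)] If $j\geq j_0$ and the conductor of $\chi$ divides $p^r$, then
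\[
\tr(h\,|\,Y_{j,\chi})=-\sum_{\alpha\notin\QQ}c_\alpha^*\,\chi(\alpha)\,(\alpha^*/n)^j.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\sqrt n\leq p^{5r/8}$. The second term of (\ref{bpadic}) is divisible by $p^{rj}$. So it is the value on $z^j$ of a continuous linear form on the functions on the disk $|z|_p\leq p^{-r}$. If $m\geq2r$, then $mr/(m+r)>5r/8$, and Lemma A of the appendix applies. It shows that the restriction of $\mu_h$ to $a+p^m\Zp$ is supported on the roots of the minimal recurrence polynomial $Q$ of $(b_j)$. Hence $\mu_h$ has finite support.

Take $m$ so large that the ball contains just one point $\alpha$ of the support. By minimality, all other roots of $Q$ lie in $|z|_p\leq p^{-r}$. If $\alpha$ has degree $d$, its norm is therefore a nonzero integer divisible by $p^{r(d-1)}$, of absolute value at most $p^{5rd/8}$. So $d\leq2$.

The difference of two points of the support has norm at most $16n^2$. Let now $m$ be minimal with $p^m>16n^2$. Each ball $a+p^m\Zp$ then contains at most one point $\alpha$ of the support. Let $\sum e_iz^i$ be its minimal polynomial, or $1$ if there is no such point. By (\ref{bpadic}), the integer $\sum e_ib_{j+i}$ is divisible by $p^{rj}$. By (\ref{bint}), it is $O(jp^{r(13/2+5j/8)})$. It therefore vanishes for $j\geq j_0$, with $j_0$ independent of $h$. For such $j$ we get
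\[
b_j=\varphi(p^m)\,\mathrm{Tr}_{\QQ(\alpha)/\QQ}(c\,\alpha^j)
\]
for some $c\in\QQ(\alpha)$, and $b_j=0$ if the ball misses the support. Letting $j\to\infty$ in (\ref{bpadic}) gives $c=c_\alpha$. As $b_{j_0}$ is an integer, $|c^*_\alpha|_p\leq p^mn^{j_0}\leq C^r$. Fourier inversion in $a$ and (\ref{split}) give (iii).
\end{proof}

\subsection{The non-classical points}
So far nothing relates the sums $Y_{j,\chi}$ for different weights. We now show that they are the fibres of one cycle.

\begin{prop}\label{companion}
There is a cycle $X'$ on $\CC^+$ such that $Y_{j,\chi}=X'_{\chi z^{-j}}$ for all $\chi$ and all $j\geq j_0$.
\end{prop}

\begin{proof}
Let $h_0$ be a tame monomial of degree $n_0$, and apply Lemma \ref{steep} to $a_p^rh_0$ for all large $r$. To an irrational point $\alpha$ of the support attach
\[
\xi=\alpha\alpha^*/(p^rn_0).
\]
Then $n_0\xi$ is a nonzero integer of absolute value at most $n_0$. So $\xi$ lies in a finite subset of $\QQ\cap\Zp$ which is independent of $r$. Moreover $\xi\neq-1$, since otherwise $\alpha^*=-\alpha$ would be a $p$-adic unit. Put
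\[
R_\xi(\kappa,T)=-\sum_r\sum_{\alpha\mapsto\xi}c_\alpha^*\,\kappa(\alpha)\,T^r,\qquad
R_{v,\chi}=\sum_{v_p(\xi)=v}(\chi\kappa^{-1})(\xi/p^v)\,R_\xi.
\]
By Lemma \ref{steep}(iii), there is an $r_1$, depending on $h_0$ and $\chi$, such that for $j\geq j_0$
\begin{equation}\label{gen}
\sum_{v\geq0}p^{vj}R_{v,\chi}(\chi z^{-j},T)=\sum_yY_{j,\chi}(y)\,h_0(y)\,\frac{(a_p(y)T)^{r_1}}{1-a_p(y)T}
\end{equation}
up to terms of degree less than $r_1$. We discard those terms.

\emph{Step 1: the series $FR_{v,\chi}$ and $FR_\xi$ are entire on $\WW\times\mathbb A^1$.} Multiply (\ref{gen}) by $F(\chi z^{-j},T)$. Each denominator on the right divides this series, and the Newton polygon of the quotient lies on or above that of $F$. So the coefficient of $T^i$ in the product has valuation at least $A_i$, where $A_i$ is independent of $j$ and $A_i/i\to\infty$.

Write $F=\sum_s(\int\kappa\,d\phi_s)T^s$, with $\Zp$-valued measures $\phi_s$. Let $\nu_i$ be the sum, over $r+s=i$ and over the $\alpha$ belonging to $r$, of the images of the measures $-c_\alpha^*\chi(\alpha z)\,d\phi_s(z)$ under $z\mapsto\xi/(\alpha z)$. This is a measure on $\Zp$ of norm at most $C^i$. The coefficient just considered is $\int x^j\,d\nu_i$. Hence
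\[
\Big|\int x^{j_0}\binom xt\,d\nu_i\Big|_p\leq\min(C^i,p^{t-A_i})\qquad(t\geq0).
\]
For general $\kappa$, the coefficient of $T^i$ in $FR_{v,\chi}$ is $\int_{p^v\Zp^\times}(\chi\kappa^{-1})(x/p^v)\,d\nu_i$. The integrand, divided by $x^{j_0}$ and extended by zero, is locally analytic, uniformly for $\kappa$ in an affinoid. By \cite{Ami64} its Mahler coefficients are $O(p^{-\eta t})$ for some $\eta>0$. The integral is thus $O(p^{-A_i/2}+C^ip^{-\eta A_i/2})$, and $FR_{v,\chi}$ is entire. Varying $\chi$ separates the finitely many $\xi$, so each $FR_\xi$ is entire too.

\emph{Step 2: the polar parts.} Fix $\chi$ and an irreducible component $\Sigma$ of the spectral curve. The closure $\Gamma$ of $\{\chi z^{-j}\}$ meets every weight disk in an uncountable set. So we can find a point of $\Sigma$, over some $\kappa_0\in\Gamma$, at and above which the reduced spectral curve and $\CC^+$ are \'etale over $\WW$. Near this point, $\Sigma$ is a graph $T=a(\kappa)^{-1}$ over a disk $B\ni\kappa_0$, and its preimage in $\CC^+$ consists of sections $y_1,\dots,y_e$.

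For $\chi z^{-j}\in B$, the vector $(Y_{j,\chi}(y_i))_i$ takes finitely many values. One value $(m_i)$ is taken on a set of weights which is dense in a nonempty open subset $U$ of $\Gamma$. Compare the polar parts of (\ref{gen}) along the graph, and let $j\to\infty$ within this set. On $U$, and hence on $B$, we find that the polar part of $R_{0,\chi}$ is
\begin{equation}\label{polar}
\sum_im_i\,h_0(y_i)\big/(1-aT).
\end{equation}
Now subtract, divide by $p^j$, and repeat. It follows that $R_{v,\chi}$ has no pole along $\Sigma$ for $v\geq1$. Note that $(m_i)$ does not depend on $h_0$.

\emph{Step 3: the multiplicities.} Let $\mathcal K$ be the field of meromorphic functions on $\Sigma$. Let $\mathcal A$ be the product of the fields of meromorphic functions on the components $Z$ of $\CC^+$ over $\Sigma$. This is a finite \'etale $\mathcal K$-algebra, and it has a basis of tame monomials. Let $m_\chi\in\mathcal A$ be the element such that
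\[
\mathrm{Tr}_{\mathcal A/\mathcal K}(m_\chi h_0)=-\mathrm{Res}_\Sigma\big(R_{0,\chi}\,dT/T\big)
\]
for $h_0$ in this basis. By (\ref{polar}), $m_\chi(y_i)=m_i$. So on each $Z$ the function $m_\chi$ is a constant integer between $0$ and $d_Z$.

On the other hand, the definition of $R_{0,\chi}$ gives $m_\chi=\sum_\xi\chi(\xi)e_\xi$. This is a finite sum over rational $p$-adic units $\xi\neq-1$, with $e_\xi\in\mathcal A$ independent of $\chi$. Consider $\mathbf e=\sum e_\xi[\xi]$ in the group algebra of $\QQ^\times\cap\Zp^\times$ over the function field of $Z$. The characters $\chi$ separate the elements of this algebra, so $\prod_{m=0}^{d_Z}(\mathbf e-m)=0$. The group is the product of $\{\pm1\}$ and a free abelian group. Hence $\mathbf e$ is supported on $\{\pm1\}$, and therefore on $\{1\}$. Thus $m_\chi|_Z$ is an integer $m_Z$ independent of $\chi$. Letting $\Sigma$ vary, put $X'=\sum m_ZZ$.

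\emph{Step 4: conclusion.} Let $R'=\sum_{r\geq1}\tr(a_p^rh_0\,|\,X'_\kappa)T^r$. The Newton polygon bound of Step 1 shows that $FR'$ is entire. By Steps 2 and 3, the meromorphic functions $R_{0,\chi}-R'$ and $R_{v,\chi}$, for $v\geq1$, have no polar divisor. So they are entire. Specialize to $\chi z^{-j}$ and use (\ref{gen}). For every $a\in\Cp^\times$ and every $h_0$, we get
\[
\sum_{a_p(y)=a}\big(Y_{j,\chi}(y)-X'_{\chi z^{-j}}(y)\big)h_0(y)=0.
\]
The points $y$ in this finite sum define distinct characters of the monoid of tame monomials. Hence all the coefficients vanish.
\end{proof}

\subsection{Proof of Proposition \ref{trace}}
Let $h$ be any monomial of degree $n$ divisible by $p$, and let $\mu_h'$ be the measure attached to $X'$. For $j\geq j_0$, Proposition \ref{companion} gives
\begin{equation}\label{two}
\tr(h\,|\,X^{\cl}_{j,\chi})=\int\chi(z)z^j\,d\mu_h-\int\chi(z)(n/z)^j\,d\mu_h'.
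\end{equation}
So $b_j$ now comes from two disks of radius $p^{-m}$, centered at $a$ and $n/a$. Lemma A applies once $p^m>n$. It shows that $\mu_h$ and $\mu'_h$ have finite support.

If the ball $a+p^m\Zp$ contains just one point $\alpha$ of the union of the supports, then
\[
b_j=\varphi(p^m)\big(c\,\alpha^j-c'(n/\alpha)^j\big),
\]
where $c$ and $c'$ are the two masses at $\alpha$. Those of $\alpha$, $n/\alpha$ which occur are the roots of a monic integral polynomial, and they have absolute value at most $\sqrt n$. If only one occurs, it is a rational integer. If both occur, they are distinct with product $n$, so they are complex conjugates. In either case they lie in $E_n$.

It follows that a difference of two such points $\alpha$, multiplied by a suitable integer, is a nonzero algebraic integer of norm at most $16n^8$. So we may take $m$ minimal with $p^m>16n^8$. Solving for $c$ and $c'$ in terms of $b_{j_0}$ and $b_{j_0+1}$, and using (\ref{bint}), we get $|c|,|c'|\ll\|h\|n^A$. Now (\ref{two}) is the required formula. \qed

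\bigskip

We will use the trace formula only through the following consequence. Fix $\chi$, and put
\[
\beta_k(h)=n^{-(k-1)/2}\tr(h\,|\,X^{\cl}_{k-1,\chi}).
\]

\begin{cor}\label{mean}
Fix $\eps>0$ and let $K$ be large. Suppose that $p\mid n$, $\|h\|\leq K^{10}$ and $K^\eps\sqrt n\leq K_0\leq K$. Then
\[
\frac1K\sum_{K<k\leq2K}|\beta_k(h)|^2\ll\frac1{K_0}\sum_{K_0/2<k\leq K_0}|\beta_k(h)|^2+K^{-100}.
\]
\end{cor}

\begin{proof}
We have $\beta_k(h)=\sum c_\gamma z_\gamma^{k-1}$ with $z_\gamma=\gamma/\sqrt n$. For $k>K_0/2$, the terms with $|z_\gamma|\leq1-K^{-\eps/2}n^{-1/2}$ are smaller than any power of $K$, and we discard them. The remaining $z_\gamma$ lie on the unit circle, except for at most one real number near each of $\pm1$. Their arguments are at least $1/(2\sqrt n)$ apart.

Let $H=\lceil100\sqrt n\rceil$. Then $|z_\gamma|^H=1-o(1)$ for the two possible exceptions. By the mean value theorem of Montgomery and Vaughan \cite{MV74}, the mean square of the remaining sum over $H$ consecutive weights starting at $k$ lies between two constant multiples of $\sum|c_\gamma|^2|z_\gamma|^{2k}$. This quantity does not increase with $k$. Cover $(K,2K]$ by such intervals, and pack $(K_0/2,K_0]$ with them.
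\end{proof}

\section{Proof of the main result}

Fix the type of a classical point whose character $\chi$ is deep, of conductor $p^m$. Let $\FF_k$ be the set of classical points of weight $k$ and of this type. They are newforms. We consider only weights of the parity allowed by the nebentypus. The main step is the following.

\begin{prop}\label{zeroone}
Let $X$ be stable and let $\delta>0$. The weights $k$ for which both $\FF_k\cap X$ and $\FF_k\setminus X$ have at least $\delta k$ elements form a set of density zero.
\end{prop}

\subsection{Local parameters}
Let $\ell\neq p$ be a prime at which the type is not square-integrable. For $f\in\FF_k$, the parameter of $\pi_{f,\ell}$ is
\[
\psi_1\,\mathrm{unr}(x)\oplus\psi_2\,\mathrm{unr}(x^{-1}),\qquad |x|=1.
\]
Here $\psi_1,\psi_2$ are unitary characters depending only on the type, and we may assume that they are either equal or distinct on inertia. Put $\Omega_\ell=\mathrm{SU}(2)$ in the first case and $\Omega_\ell=\mathrm{U}(1)$ in the second. Then $f$ defines a conjugacy class in the connected compact group $\Omega=\prod\Omega_\ell$. At $p$ we are in the second case, with parameter $u_f=a_p(f)/p^{(k-1)/2}$. We keep this parameter separate.

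The irreducible characters of $\Omega$ are the products $\Phi_\nu$ of the characters $\tr\mathrm{Sym}^{\nu_\ell}$, with $\nu_\ell\geq0$, and $x^{\nu_\ell}$, with $\nu_\ell\in\ZZ$. Put $|\nu|=\prod\ell^{|\nu_\ell|}$. If $n=|\nu|$ is prime to $N$, then $\Phi_\nu(f)$ is the normalized eigenvalue $\lambda_f(n)=T_n(f)/n^{(k-1)/2}$, times a constant of absolute value $1$. Integrals and norms on $\Omega$ are taken for the Haar probability measure.

The Plancherel measure has density
\[
D=\sum_\nu\widehat D(\nu)\Phi_\nu=\prod_{\Omega_\ell=\mathrm{SU}(2)}\ \sum_{i\geq0}\ell^{-i}\tr\mathrm{Sym}^{2i}.
\]
Each factor is positive, has mean $1$, and is $1+O(\ell^{-1})$. So $D$ and $D^{-1}$ lie in $L^q$ for all finite $q$. The usual trace formula gives, for some $c>0$ and some $A$,
\begin{equation}\label{plancherel}
|\FF_k|=ck+O(1),\qquad\sum_{f\in\FF_k}\Phi_\nu(f)=|\FF_k|\,\widehat D(\nu)+O(|\nu|^A).
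\end{equation}
Indeed, one takes pseudo-coefficients at infinity and at the square-integrable primes, and elements of the Hecke algebras of the types at the other primes. The central term is the main term. The other terms are bounded uniformly in $k$, and polynomially in the support and size of the test function (cf.\ \cite{Ser97}, \cite{Wei09}, \cite{Shi12}).

We also need the classical large sieve.

\begin{lemma}\label{sieve}
Let $f$ run over any set of newforms of weight $k\geq3$ and level dividing $Np^m$. For $Y\geq k$,
\[
\sum_{n\leq Y}\Big|\sum_ft_f\lambda_f(n)\Big|^2\ll Y^{1+\eps}\sum_f|t_f|^2.
\]
Consequently the matrix $(\Phi_\nu(f))_{|\nu|\leq Y,\,f\in\FF_k}$ has operator norm $O(Y^{1/2+\eps})$.
\end{lemma}

\begin{proof}
The form $G=\sum t_ff$ has squared Petersson norm $O((4\pi)^{-k}\Gamma(k)k^\eps\sum|t_f|^2)$. The region $0\leq x\leq1$, $y\geq(k-2)/(4\pi Y)$ covers the modular curve $O(Y/k)$ times. By Parseval's formula, the integral of $|G|^2y^{k-2}$ over this region is at least $\frac12(4\pi)^{1-k}\Gamma(k-1)$ times the left side. This proves the inequality. In the last assertion, the primes dividing $N$ contribute only a power of $\log Y$.
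\end{proof}

The next identity is an approximate functional equation. Using Rankin--Selberg $L$-functions to obtain orthogonality in a family is standard (see \cite{DK00}).

\begin{lemma}\label{RS}
There are a constant $v>0$ and functions $V_k$, with
\[
V_k(y)=v+O((y/k)^{1/2}),\qquad V_k(y)\ll_B(k/y)^B\quad\text{for every }B\geq1,
\]
such that for distinct $f,g\in\FF_k$ with $k\geq3$,
\[
\sum_\nu\sum_{i\in\ZZ}V_k(|\nu|p^{|i|})\,\Phi_\nu(f)\overline{\Phi_\nu(g)}\,(u_f/u_g)^i=0.
\]
\end{lemma}

\begin{proof}
A computation of Euler factors, with the same outcome for $\mathrm{SU}(2)$ and $\mathrm U(1)$, gives
\[
L(s,\pi_f\times\widetilde\pi_g)=Z(s)\sum_{\nu,i}\Phi_\nu(f)\overline{\Phi_\nu(g)}\,(u_f/u_g)^i\,(|\nu|p^{|i|})^{-s}.
\]
Here $Z(s)$ is $\zeta(2s)$ times one factor for each square-integrable prime $\ell$. That factor is $1$, $1+\ell^{-s}$, or $(1+\ell^{-s})/(1-\ell^{-s-1})$. In particular $v=-Z(0)$ is positive.

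This $L$-function is symmetric in $f$ and $g$. Its conductor $\mathfrak q$ and its local root numbers do not depend on the pair $(f,g)$: at a prime of the second kind, the two ramified characters in the tensor product are inverse to each other. So the global root number is the same as for $f=g$, namely $1$. Put
\[
\gamma(s)=\mathfrak q^{s/2}(2\pi)^{-2s}\,\Gamma(s)\,\Gamma(s+k-1)/\Gamma(k-1).
\]
For $f\neq g$, the function $\gamma(s)L(s,\pi_f\times\widetilde\pi_g)$ is entire and invariant under $s\mapsto1-s$ (\cite{Jac72}). Its product with $2s-1$ therefore has integral zero over the line $\mathrm{Re}(s)=2$. This is the stated identity, with
\[
V_k(y)=\frac1{2\pi\sqrt{-1}}\int_{(2)}(2s-1)Z(s)\gamma(s)\,y^{-s}\,ds.
\]
The estimates follow on moving the line to $\mathrm{Re}(s)=-1/2$ and to $\mathrm{Re}(s)=B$.
\end{proof}

\subsection{Proof of Proposition \ref{zeroone}}
Let $\eta>0$ be a small constant, to be chosen below, and let $K$ be large. Choose an integer $s_0$ such that $L=K/p^{s_0}$ lies in $[K^\eta,pK^\eta)$. We take $K<k\leq2K$. The number $\eps>0$ is arbitrarily small in terms of $\eta$. For $S\subset\FF_k$, put
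\[
b_S(\nu,r)=\sum_{g\in S}\Phi_\nu(g)u_g^r,\qquad
P_S=\frac1k\sum_{|\nu|\leq L^2}V_k(|\nu|p^{s_0})\,\overline{b_S(\nu,0)}\,\Phi_\nu.
\]

The trace formula says nothing about $r=0$. The purpose of the shift by $s_0$ in the next proof is to make the sum with $r=0$ short.

\begin{lemma}\label{short}
Let $X$ be stable and $S=\FF_k\cap X$. Then
\[
\frac1K\sum_{K<k\leq2K}\ \frac1k\sum_{f\in\FF_k\setminus S}|P_S(f)|^2\ll L^{-1/2+\eps}.
\]
\end{lemma}

\begin{proof}
Let $f\notin S$. Multiply the identity of Lemma \ref{RS} by $(u_g/u_f)^{s_0}$, and sum over $g\in S$. This gives
\[
P_S(f)=-\frac1k\sum_{r\neq0}\sum_\nu V_k(|\nu|p^{|r+s_0|})\,\overline{b_S(\nu,r)}\,\Phi_\nu(f)u_f^r+O(K^{-10}),
\]
where the sum is restricted to $|\nu|p^{|r+s_0|}\leq K^{1+\eps}$. Only $O(\log K)$ values of $r$ occur. By Lemma \ref{sieve},
\begin{equation}\label{first}
\sum_{f\notin S}|P_S(f)|^2\ll K^{-1+O(\eps)}\sum_{r\neq0}\sum_\nu|b_S(\nu,r)|^2+1.
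\end{equation}
In this range $|\nu|\leq K^{1+\eps}$ and $|\nu|p^{|r|}\leq K^{2+\eps}/L$. Complex conjugation preserves these two conditions and changes the sign of $r$. So it suffices to treat $r\geq1$.

We next express $b_S(\nu,r)$ by monomials. We may discard the components of $X$ whose classical points have nonzero monodromy at a set of primes dividing $N$ different from that of our type. What remains is stable. On $X^{\cl}_{k-1,\chi}$, the indicator function of $\FF_k$ is then a fixed polynomial in finitely many normalized traces $t_w/(\deg t_w)^{(k-1)/2}$. Indeed, finitely many elements of inertia separate the possible inertial types. These determine the nebentypus. At each square-integrable prime there remain at most two representations, and one further trace separates them. At any other prime $\ell\mid N$, the factor of $\Phi_\nu$ is a combination, with bounded coefficients, of $O(1+|\nu_\ell|)$ normalized traces of degree at most $\ell^{|\nu_\ell|}$. Finally, all points of $\FF_k$ have the same multiplicity in $[S_k(\chi)]$.

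Write $\nu=(n,\nu')$, with $n$ prime to $Np$ and $\nu'$ supported at $N$. We conclude that $b_S(\nu,r)$ is a combination, with bounded coefficients, of $O(K^\eps)$ terms $\beta_k(a_p^rT_nh')$. The tame monomials $h'$ depend only on $\nu'$. They satisfy $\|h'\|\ll|\nu'|$, and their normalized values are bounded on the classical points of $X$.

The monomials $a_p^rT_nh'$ have degree $O(K^{2+\eps}/L)$. So Corollary \ref{mean} applies with $K_0=K^{1+2\eps}L^{-1/2}$. In a weight $k'\in(K_0/2,K_0]$ there are $O(K_0)$ classical points, and Lemma \ref{sieve} gives
\[
\sum_{n\leq K^{1+\eps}}|\beta_{k'}(a_p^rT_nh')|^2\ll K^{1+O(\eps)}K_0.
\]
There are $O(K^\eps)$ choices of $r$ and $\nu'$. Hence the average of (\ref{first}) over $k$ is $O(K^{O(\eps)}K_0)$. Dividing by $k$ and renaming $\eps$ proves the lemma.
\end{proof}

Give $\mathrm{SU}(2)$ and $\mathrm U(1)$ the metrics of the unit spheres. The Laplacian $\Delta$ acts on $\Phi_\nu$ by a scalar of size $O(\log^2|\nu|)$, and its spectral gap on any finite product of the $\Omega_\ell$ is at least $1$.

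\begin{lemma}\label{moments}
For every $S$ and every fixed $q$, we have $\|P_S\|_q\ll L^\eps$ and $\|\nabla P_S\|_4\ll L^\eps$.
\end{lemma}

\begin{proof}
Lemma \ref{sieve} gives $\|P_S\|_2\ll L^\eps$. We claim that if $P$ and $P'$ are combinations of the $\Phi_\nu$ with $|\nu|\leq Y$, then
\[
\|PP'\|_2\ll Y^\eps\|P\|_2\|P'\|_2.
\]
The $\mathrm U(1)$ factors are finite in number and cost a power of $\log Y$, so we may ignore them and index characters by integers. By the Hecke relations, the coefficient of $\Phi_e$ in $PP'$ is $\sum_{e_1e_2=e}\sum_da_{de_1}a'_{de_2}$, where $a$ and $a'$ are the coefficients of $P$ and $P'$. The claim follows from the Cauchy--Schwarz inequality and the divisor bound. Iterating it bounds $\|P_S\|_q$. For the gradient, use $|\nabla P|^2=\frac12\Delta|P|^2-\mathrm{Re}(\bar P\Delta P)$.
\end{proof}

Now suppose that Proposition \ref{zeroone} fails. Then, for arbitrarily large $K$, a fixed positive proportion of the weights in $(K,2K]$ have both sets of size at least $\delta k$. Apply Lemma \ref{short} to $X$ and to the union of the other components. We find one such weight $k$ for which $P=P_{\FF_k\cap X}$ and $Q=P_{\FF_k\setminus X}$ satisfy
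\begin{equation}\label{min}
\frac1k\sum_{f\in\FF_k}\min(|P(f)|,|Q(f)|)^2\ll L^{-1/2+\eps}.
\end{equation}

The coefficients of $P$ and $Q$ are bounded. So by (\ref{plancherel}), the average over $\FF_k$ of a product of at most six of $P,\bar P,Q,\bar Q$ differs from its integral against $D$ by $O(L^{A'}/K)$, for some constant $A'$. We choose $\eta$ so small that this error, and the one in the next paragraph, is $O(L^{-1})$. We have $|PQ|^2\leq\min(|P|,|Q|)(|P|+|Q|)^3$. Using (\ref{min}), Lemma \ref{moments} and the Cauchy--Schwarz inequality, we get
\begin{equation}\label{product}
\int_\Omega|PQ|^2D\ll L^{-1/4+\eps}.
\end{equation}

On the other hand, $P+Q=P_{\FF_k}$ is known. By (\ref{plancherel}), it differs from $k^{-1}|\FF_k|\sum_{|\nu|\leq L^2}V_k(|\nu|p^{s_0})\widehat D(\nu)\Phi_\nu$ by $L^{O(1)}/K$ in $L^2$. The coefficient $\widehat D(\nu)$ is nonzero only when $|\nu|$ is a square $d^2$, for at most one $\nu$ for each $d$, and then it equals $1/d$. Put $c'=v|\FF_k|/k$, which is bounded above and below. Lemma \ref{RS} gives
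\begin{equation}\label{sum}
\|P+Q-c'D\|_2^2\ll L^{-1}+\sum_dd^{-2}\min(1,d^2/L)\ll L^{-1/2}.
\end{equation}

Let $\vartheta=L^{-1/50}$. Let $\mathcal B\subset\Omega$ be the set on which $|P+Q|<\vartheta$ or $|PQ|>\vartheta^2/16$. The set where $c'D<2\vartheta$ has measure $O(\vartheta^{10})$, because $D^{-1}\in L^{10}$. Outside it we apply Markov's inequality to (\ref{product}) and (\ref{sum}). This yields
\[
\mathrm{vol}(\mathcal B)\ll\vartheta^{10}+\vartheta^{-5}L^{-1/4+\eps}+\vartheta^{-2}L^{-1/2}\ll L^{-1/8}.
\]
Outside $\mathcal B$, one of $|P|$, $|Q|$ is at least $\vartheta/2$ and the other is at most $\vartheta/8$.

Let $\omega$ be a smooth function equal to $0$ on $[0,1/4]$ and to $1$ on $[1/3,\infty)$, and put $\Psi=\omega(|P|/\vartheta)$. This function depends on finitely many coordinates, and its gradient vanishes outside $\mathcal B$. The Poincar\'e inequality and Lemma \ref{moments} give
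\[
\mathrm{vol}(\Psi=0)\,\mathrm{vol}(\Psi=1)\leq\mathrm{Var}(\Psi)\leq\int|\nabla\Psi|^2
\ll\vartheta^{-2}\,\mathrm{vol}(\mathcal B)^{1/2}\,\|\nabla P\|_4^2\ll L^{-1/50}.
\]
The two sets on the left cover the complement of $\mathcal B$, so one of them has measure $O(L^{-1/50})$. Hence one of $|P|$, $|Q|$ is at most $\vartheta$ outside a set of measure $O(L^{-1/50})$. By Lemma \ref{moments}, its integral is $O(L^{-1/100+\eps})$.

But $\int P_S=V_k(p^{s_0})|S|/k$, and $V_k(p^{s_0})=v+O(L^{-1/2})$. So both $\int|P|$ and $\int|Q|$ are at least $v\delta/2$. This is a contradiction for large $K$. \qed

\subsection{Proof of Theorem \ref{main}}
Let $Z$ and $Z'$ be components through the two given points. They lie over the same weight disk. By the discussion after Theorem \ref{halo}, they contain classical points $f$ and $g$ with a common weight $k_1$ and a common deep character. By Lemma \ref{types}(i), $f$ and $g$ have the same type. Form $\FF_k$ for this type.

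Let $X_1$ and $X_2$ be the unions of the components linked to $Z$ and to $Z'$. Both are stable. By Proposition \ref{density}, each contains at least $k/(2p)$ points of $\FF_k$ for all large $k\equiv k_1\bmod2(p-1)$. By Proposition \ref{zeroone}, they must have a classical point in common. Hence $X_1=X_2$. \qed

\begin{proof}[Proof of Corollary \ref{squarefree}]
First take two such components over the same weight disk. Choose a deep odd character $\chi$ whose order is divisible only by $2$ and $p$. Choose classical points $f$ and $g$ on the two components, with character $\chi$ and a common weight $k$, which is necessarily odd. For $\ell\mid N$, the local component is an unramified twist of the Steinberg representation. It is determined by the $U_\ell$-eigenvalue $\pm\sqrt{\chi(\ell)}\,\ell^{(k-2)/2}$. The field $\QQ(\mu_{2^\infty p^\infty})$ is unramified at the primes dividing $N$. So the automorphisms fixing it change the signs of the $\sqrt\ell$ independently. Some conjugate of $f$ thus has the type of $g$, and Theorem \ref{main} applies.

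It remains to pass between weight disks. Index them by the even class $i\bmod p-1$ for which $\chi(z)z^k=z^i$ on $\mu_{p-1}$. A component over the disk $i$ has classical points with $k$ in any given class modulo $p-1$, for a suitable deep $\chi$. The complex conjugate of such a point lies over the disk $2k-i$. Every even class is of this form.
\end{proof}

\section*{Appendix: A rationality criterion}

The following is a case of the P\'olya--Bertrandias theorem \cite[Chapter 5]{Ami75}. We include the short proof, since we need some information about the recurrence.

\begin{lemmaA}
Let $a_1,a_2\in\Zp$ with $|a_1-a_2|_p=1$, and let $m_1,m_2\geq1$. Let $D_i$ be the disk $|z-a_i|_p\leq p^{-m_i}$, and let $\Lambda_i$ be a continuous linear form on $\OO(D_i)$. Put $e=m_1m_2/(m_1+m_2)$. Suppose that for $j\geq j_1$ the number
\[
b_j=\Lambda_1(z^j)+\Lambda_2(z^j)
\]
is an integer of absolute value $O(jR^j)$, where $1\leq R<p^e$. Then $(b_j)_{j\geq j_1}$ satisfies a linear recurrence. Its monic minimal polynomial $Q$ has the following properties.
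\begin{enumerate}
\item[(i)] $Q\in\ZZ[z]$, and its complex roots have absolute value at most $R$.
\item[(ii)] Its roots in $\Cp$ lie in $D_1\cup D_2$, and $\Lambda_i$ vanishes on $z^{j_1}Q\,\OO(D_i)$.
\end{enumerate}
\end{lemmaA}

\begin{proof}
Let $\mathcal O=\OO(D_1)\times\OO(D_2)$, and put $\Lambda(g)=\Lambda_1(z^{j_1}g)+\Lambda_2(z^{j_1}g)$. For $i\geq0$, let
\[
i_1=\lfloor im_2/(m_1+m_2)\rfloor,\qquad G_i=(z-a_1)^{i_1}(z-a_2)^{i-i_1}.
\]
Then $G_i$ is monic of degree $i$, and its norm in $\mathcal O$ is $O(p^{-ei})$. The Hankel determinant
\[
H_d=\det(b_{j_1+i+i'})_{0\leq i,i'<d}=\det(\Lambda(G_iG_{i'}))_{0\leq i,i'<d}
\]
is an integer. For some constant $C$ it satisfies
\[
|H_d|\leq d!\,(Cd)^dR^{d(d-1)},\qquad|H_d|_p\leq C^dp^{-ed(d-1)}.
\]
So $H_d=0$ for all large $d$, and Kronecker's criterion gives a recurrence. Fatou's lemma gives $Q\in\ZZ[z]$, and the growth of $b_j$ bounds the complex roots.

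The form $\Lambda$ vanishes on $Q\,\Cp[z]$. Polynomials are dense in $\mathcal O$, so it vanishes on $Q\,\mathcal O$. A linear factor of $Q$ with root outside $D_1\cup D_2$ would be a unit of $\mathcal O$, contrary to the minimality of $Q$. This proves (ii).
\end{proof}

\end{document}
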